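# Log-concave sampling with $\sqrt\kappa\,(\kappa d/\varepsilon)^{o(1)}$ gradient queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a strongly log-concave density on $\mathbb R^d$ with condition number $\kappa$ can be sampled to total variation error $\varepsilon$, from a cold start, with $\sqrt\kappa\,(\kappa d/\varepsilon)^{o(1)}$ gradient queries. This matches the known lower bound up to the subpolynomial factor, which is known not to be replaceable by a polylogarithm.

## 1. Introduction

Let $V\in C^2(\mathbb R^d)$ satisfy $\kappa^{-1}I\preceq\nabla^2V\preceq I$, and let $\pi\propto e^{-V}$. The kinetic Langevin diffusion relaxes to $\pi$ in time of order $\sqrt\kappa$ [CLW, Lu]. A main reason to study total variation (TV) mixing of its discretizations, as Bou-Rabee, Cox and Schieven do [BCS], is the hope of a sampling analogue of Nesterov's method, using about $\sqrt\kappa$ gradients in any dimension.

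The direct routes meet obstacles. Markovian couplings miss the TV decay rate even for quadratic potentials [BCS], and standard splittings provably do not accelerate [B]. The following query bounds were known, up to logarithms.

| Reference | Queries | Start |
|---|---|---|
| Altschuler–Chewi–Zhang [ACZ] | $\kappa^{5/6}d^{5/3}\varepsilon^{-2/3}$ | cold |
| Lu–Luo [LL] | $\kappa^{1/2}d$ | cold |
| Yuan–Guo–Chen [YGC] | $\kappa^{6/7}d^{1/4}$ | cold |
| Chen–Chewi–Lu–Zhang [CCLZ]; [YGC] | $\kappa^{1/2}d^{1/4}$ | warm |
| OpenAI [O] ($\kappa=2$); Guo et al. [G] | $\kappa\,(\kappa d/\varepsilon)^{o(1)}$ | cold |

See also [CCRZ] for a kinetic sampler with dimension dependence $d^{1/3}$. Each of these bounds that is sublinear in $\kappa$ pays a power of $d$, even from a warm start.

**Theorem 1.** *For every $\nu>0$ there is $C_\nu<\infty$ with the following property. Given $d$, $\kappa$, $\varepsilon\in(0,1)$ and the minimizer of $V$, a randomized algorithm returns a sample within TV distance $\varepsilon$ of $\pi$. On every run it evaluates $\nabla V$ at most*
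$$C_\nu\sqrt\kappa\,(\kappa d/\varepsilon)^\nu$$
*times.*

Gaussian targets already require $\Omega(\min\{d,\sqrt\kappa\})$ queries [CDLLN, ZS1], so the exponent $1/2$ is optimal. For $\kappa=2$, sampling requires $\exp(\Omega(\log^{1/3}d))$ queries [ZS2], so the last factor cannot be polylogarithmic. The theorem concerns query complexity, and our constants $C_\nu$ are very large.

**Plan.**

- Section 3 proves accelerated entropy decay for a discrete kinetic chain built from a *half-turn* kernel. The coupling is optimized anew at every step and is never propagated in time.
- Section 4 implements a half-turn at equilibrium. This lets us *clone*: one exact sample yields a second, independent one.
- Section 5 uses clones to evaluate a smoothed gradient with small Gaussian error.
- Section 6 uses these gradients to build a half-turn that is stable far from equilibrium.
- Section 7 closes a recursion on $\kappa$.

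**Credit.** Alternating reflections and half-turns in the proximal sampler [LST] comes from [CCLZ, YGC]. Section 3 is a discrete relative of Lu's Wasserstein corrector [Lu]. The transport, the centering flow and the noisy recursion in Section 4 adapt the strategy of [O]. We need a version that retains its Gaussian seed and has positive weights, and we prove it here. The random quadrature in Section 6 is in the spirit of [SL].

## 2. Tools

### 2.1 Conventions and cited results

Assume $d\ge2$, adding a Gaussian coordinate if necessary. Fix $D\ge\max(d,\kappa,1/\varepsilon)$, larger than any required constant. The same $D$ is used in all subproblems.

A quantity is *negligible*, written $\iota$, if for each prescribed $A$ it can be made at most $D^{-A}$ by raising approximation orders and iteration counts. Constants $C$ may depend on $A$ and on fixed exponents, but not on $V,d,\kappa,D$. The notation $\tilde O$ hides powers of $\log D$. We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for their $L^2$ norms, and $G$ for a fresh standard Gaussian.

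The *split norm* $|T|_{\rm sp}$ of a tensor is its largest operator norm over all divisions of its indices into two nonempty groups. Apart from classical facts, we use two results.

**(F1)** [G, Theorem 1] If $V\in C^2$ is $1$-smooth and $\pi$ has log-Sobolev constant $1/\kappa$, then for each $\nu>0$, TV error $\varepsilon<1/4$ is achievable from any point $x_0$ with at most $C_\nu\kappa(d+\kappa+\varepsilon^{-1}+|\nabla V(x_0)|^2)^\nu$ gradient queries.

**(F2)** [O, §3, all-split cumulant bound] If a random vector has exponential moments and satisfies a Poincaré inequality with constant $c$, its cumulant tensor of order $j\ge2$ has split norm at most $C_jc^{j/2}$.

We describe ideal procedures that call exact subroutines $D^{O(1)}$ times, and then replace these calls one at a time at negligible cost in TV.

Every point generated by an ideal procedure is at $L^2$ distance $D^{O(1)}$ from the minimizer. For chain states this follows from the entropy bounds below. All other points are obtained from these states and Gaussian noise by polynomially Lipschitz operations. Outside an event of negligible probability, contractions therefore converge in $O(\log D)$ steps. Likewise, Nesterov's method locates the minimizer of a subproblem with condition number $\kappa'$ to negligible error in $\tilde O(\sqrt{\kappa'})$ queries. We include this preprocessing without further mention. In particular, (F1) gives negligible error at cost $O(\kappa' D^\nu)$ for every fixed $\nu>0$.

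We use Talagrand's inequality $W_2^2(\rho,\mu)\le2\mathrm{KL}(\rho|\mu)/c$ for $c$-strongly log-concave $\mu$, and the bound
$$\mathrm{KL}\big(\rho*N(0,vI)\,\big|\,\mu*N(0,vI)\big)\le W_2^2(\rho,\mu)/(2v).\tag{1}$$

### 2.2 Smoothing and noisy copies

Let $Y_t=X+B_t$, where $X\sim\pi$ and $B$ is an independent Brownian motion. Write $\pi_t=e^{-V_t}$ for the law of $Y_t$, and $g_t=\nabla V_t$. We call $t$ the *level*.

Let $R_{t\to u}(y)$ be the law of $Y_u$ given $Y_t=y$, and put $R_t=R_{t\to0}$. The law $R_t(y)\propto e^{-V(x)-|x-y|^2/2t}$ has condition number at most $1+t$. A draw from $R_{t\to u}(y)$ is a draw from $R_t(y)$ followed by a Brownian bridge. For $X\sim R_t(y)$,
$$g_t(y)=\mathbb E\nabla V(X)=\frac{y-\mathbb EX}{t},\qquad \frac{I}{\kappa+t}\preceq\nabla g_t\preceq\frac{I}{1+t}.$$
Derivatives in $y$ are cumulants of $(X,\nabla V(X))$, a vector with Poincaré constant at most $2t$. Hence (F2) gives
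$$|\nabla^jg_t|_{\rm sp}\le C_j\min\{t^{(1-j)/2},\,t^{-(1+j)/2}\},\qquad j\ge1.\tag{2}$$

Run the Langevin diffusions for all the laws $R_t(y)$ from time $-\infty$ with one Brownian motion. This gives variables $X_y\sim R_t(y)$ with
$$|X_y-X_{y^*}|\le|y-y^*|,\qquad \|X_y-X_{y^*}-(y-y^*)\|\le t\,\|\nabla V(X_y)-\nabla V(X_{y^*})\|.\tag{3}$$
The first bound follows from convexity. For the second, $\omega=X_y-X_{y^*}-(y-y^*)$ is stationary and solves $\dot\omega=-\omega/t-(\nabla V(X_y)-\nabla V(X_{y^*}))$. In the analysis, we may thus regard a draw from $R_t(y)$ as a random $1$-Lipschitz function of $y$.

A *$\sigma$-copy* of a possibly unknown vector $v$ is $v+\sigma G$. It can be *split* into $n$ independent $\sigma\sqrt n$-copies by adding the vectors $\sigma\sqrt n(G_i-\bar G)$. One can always increase the noise of a copy.

**Lemma 2 (unknown centre).** *Let $f$ be convex, $I\preceq Q\preceq2I$, and $\mu\propto\exp(-f(x)-\frac12x^TQx+\ell\cdot x)$. Consider the chain*
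$$c=\tfrac13\big(\ell+(3I-Q)x+(3I-Q)^{1/2}G\big),\qquad x'\sim R^f_{1/3}(c),$$
*where $R^f$ is defined using $f$ in place of $V$. Each step needs only one $1$-copy of $\ell$. The law $\mu$ is invariant, and at stationarity $x$ given $c$ has law $R^f_{1/3}(c)$. After $O(\log D)$ steps the error is negligible in $W_2$ and in TV. Shifting all copies by $u$ moves the output by at most $|u|$.*

*Proof.* Completing the square shows that this is a Gibbs sampler for $(x,c)$. By (3), each step is $2/3$-Lipschitz in $x$ and $1/3$-Lipschitz in the copy. The TV bound follows from (1). ∎

Suppose the potential of $\mu$ has Hessian between $I$ and $CI$. To *$\sigma$-stir* a point $w$ is to observe a $\sigma$-copy of it and redraw $w$ from the posterior under the prior $\mu$. This preserves $\mu$. If $w\sim\rho$, it changes the mean by at most
$$C\sigma^2\sqrt{\mathrm{KL}(\rho|\mu)}.\tag{4}$$
Indeed, the posterior mean differs from the observation by $\sigma^2$ times the score of $\mu*N(0,\sigma^2I)$. This score is $C$-Lipschitz and has mean zero at equilibrium, so Talagrand's inequality applies.

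### 2.3 Dimension-free calculus

Call a map *tame* if each of its derivatives of order $j\ge1$ has split norm at most $C_j$. For a matrix field we also require a bounded operator norm.

Contracting one index between two tensors is submultiplicative for split norms, because each unfolding of the result is a product of two unfoldings tensored with identities. By the chain rule and Gronwall's inequality, tameness is preserved by composition, bounded-time flows, fixed points of uniform contractions, and inversion near the identity. Contracting one index of an arbitrary tensor with a tensor of bounded split norm increases its Frobenius norm by at most a constant factor.

For $\mu\propto e^{-E}$, write $\nabla^*u=\nabla E\cdot u-\operatorname{div}u$. Let $H^j$ denote the $L^2(\mu)$ Sobolev spaces.

**Lemma 3.** *Let $\mu$ be strongly log-concave on a space of dimension $O(d)$, with $\nabla E$ tame.*

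(a) *The operator $\nabla^*:H^{j+1}\to H^j$ has norm at most $C_j$.*

(b) *Let $J$ be antisymmetric with $J/\lambda$ tame. The flow $\dot w_i=\nabla^*(J_{i\cdot})(w)$ preserves $\mu$, and at stationarity*
$$\|\partial_t^kF(w_t)\|\le C_k\lambda^k\|\nabla F\|_{H^{2k-1}}.$$

(c) *If $F$ is tame and $L$ is a fixed positive power of $D$, then $\|\nabla F\|\le L\|F\|+\iota$.*

*Proof.* Integration by parts gives $\|\nabla^*u\|^2\le\|\nabla u\|^2+C\|u\|^2$. The commutator of $\nabla$ and $\nabla^*$ is multiplication by $\nabla^2E$, so (a) follows by induction.

By antisymmetry, the generator in (b) is $F\mapsto\nabla^*(J^T\nabla F)$. This has $\mu$-mean zero, and the velocity has linear growth, so $\mu$ is invariant. Iterating (a) gives the bound.

For (c), put $\mathcal N=\nabla^*\nabla$. The spectral theorem gives $\|\nabla F\|^2\le L^2\|F\|^2+L^{2-4j}\|\mathcal N^jF\|^2$. By (a), $\|\mathcal N^jF\|\le C_j\sqrt d$. Take $j$ large. ∎

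Let $\mathcal I$ be a time interval, and let $\mathsf m$ be a probability measure on it that dominates one third of the uniform law. For a random process $F_t$, let $\operatorname{dist}_n(F)$ be its $L^2(\mathbb P\otimes\mathsf m)$ distance from polynomials in $t$ of degree at most $n$ with random coefficients. The nearest polynomial is obtained by projecting in $t$. This projection commutes with spatial derivatives and is bounded in supremum norm. For uniformly tame matrix processes $A$ and $B$, we get
$$\begin{aligned}
\operatorname{dist}_{n+1}\Big(\int^tF\Big)&\le C|\mathcal I|\operatorname{dist}_n(F),\\
\operatorname{dist}_{2n}(AB)&\le C\big(\operatorname{dist}_n(A)+\operatorname{dist}_n(B)\big),\\
\operatorname{dist}_{n'}(A^{-1})&\le C\operatorname{dist}_n(A)+\iota .
\end{aligned}\tag{5}$$
The first approximation holds uniformly in $t$. The second follows by multiplying the two projections. The third assumes that $A-I$ is a negative power of $D$ times a tame field, and follows from a truncated Neumann series. The degree $n'$ depends only on $n$, that power and the target accuracy. By the Leibniz rule, (5) also holds with $H^j$ in place of $L^2(\mathbb P)$.

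## 3. Acceleration from half-turns

In this section $\pi_t$ and $R_t$ refer to a potential $U$ with $\alpha I\preceq\nabla^2U\preceq I/10$. Fix $s\le1/2$ and $h\le1$. We assume that $\alpha,s,h\ge D^{-O(1)}$.

Consider the equilibrium pair $x\sim\pi_{1-s}$, $z=x+\sqrt s\,G$. The law of $x$ given $z$ is $\mu_z=R_{1\to1-s}(z)$, with mean $z-s\nabla U_1(z)$.

**Definition.** A family of kernels $x\mapsto x'$ indexed by $z$ is a *half-turn*, with constant $\Lambda\ge1$ and error $\chi(z,x)\ge0$, if the following hold whenever $x\sim\rho$ and $K=\mathrm{KL}(\rho|\mu_z)<\infty$.

- **(H1)** $\mathrm{KL}(\operatorname{law}(x')\,|\,\mu_z)\le(1+\iota)K+\iota$.
- **(H2)** There is a random point $q$ with $W_2^2(\operatorname{law}(q),R_1(z))\le\Lambda K+\iota$ and
$$\mathbb E(x+x')=2z-2s\,\mathbb E\nabla U(q)+\beta,\qquad|\beta|^2\le\Lambda s^2\alpha K+\mathbb E\chi(z,x).$$

Put $\gamma=\sqrt{s\alpha}$. Starting from $Z_0$, set $Z_1=Z_0+\sqrt s\,G$. Even indices carry $x$-variables and odd indices carry $z$-variables. For $j\ge1$, define $Z_{j+1}$ as follows.

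- With probability $\gamma$, draw it from its equilibrium conditional law given $Z_j$.
- Otherwise, if $j$ is even, put $Z_{j+1}=2Z_j-Z_{j-1}$.
- Otherwise, if $j$ is odd, apply the half-turn at $z=Z_j$ to $x=Z_{j-1}$.

**Proposition 4.** *Let $n=\lceil C\Lambda/(h\gamma)\rceil$. Choose an odd $J\le n$ with probability proportional to $n+1-J$, and put $Z=Z_J+\sqrt{h/\alpha}\,G$. Then*
$$\mathrm{KL}(\operatorname{law}(Z)\,|\,\pi_{1+h/\alpha})\le\tfrac12\mathrm{KL}(\operatorname{law}(Z_0)\,|\,\pi_{1-s})+\iota+D^{O(1)}\!\!\sum_{j\le n\text{ odd}}\!\!\mathbb E\chi(Z_j,Z_{j-1}).$$

*Proof.* Let $K_j$ be the relative entropy of $(Z_{j-1},Z_j)$ with respect to the equilibrium pair. Let $e_j$ be its conditional part given $Z_j$. Then $K_1=\mathrm{KL}(\operatorname{law}(Z_0)|\pi_{1-s})$. The chain rule, convexity and (H1) give $K_{j+1}\le K_j-\gamma e_j/2+\iota$. Hence
$$\sum_{j\le n}e_j\le2K_1/\gamma+\iota.\tag{6}$$

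Let $w_j$ be half the squared $W_2$ distance of $Z_j$ from its equilibrium law. Take an optimal pair $(Z_j,Z_j^*)$ and put $\Delta=Z_j-Z_j^*$. Given this pair, couple the conditional law of $Z_{j\pm1}$ given $Z_j$ with the equilibrium conditional law given $Z_j^*$. Write the resulting differences as $\Delta+\theta_\pm$. Expanding squares gives
$$u_j:=w_{j+1}-w_j+(1-\gamma)(w_{j-1}-w_j)\le\mathbb E\langle\Delta,\theta_++(1-\gamma)\theta_-\rangle+\tfrac12\|\theta_+\|^2+\tfrac12\|\theta_-\|^2.\tag{7}$$

*Even $j$.* The conditional mean of $\theta_++(1-\gamma)\theta_-$ is zero. Talagrand's inequality provides couplings with $\|\theta_\pm\|^2\le2se_j$. Thus $u_j\le2se_j$.

*Odd $j$.* Condition on $(Z_j,Z_j^*)=(z,z^*)$, and let $K$ be the conditional relative entropy at $z$. By (H2), the mean of $\theta_++(1-\gamma)\theta_-$ equals
$$-2s(1-\gamma)\big(\mathbb E\nabla U(q)-\nabla U_1(z^*)\big)-\gamma s\big(\nabla U_1(z)-\nabla U_1(z^*)\big)+(1-\gamma)\beta.$$
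The middle term has nonpositive inner product with $\Delta$.

Take $X_z,X_{z^*}$ from (3), and write $q=X_z+\omega$ with $\|\omega\|^2\le\Lambda K+\iota$. Put $\Gamma=\nabla U(q)-\nabla U(X_{z^*})$. By (3), $\|q-X_{z^*}-\Delta\|\le\|\Gamma\|+2\|\omega\|$. Averaging cocoercivity and strong monotonicity gives
$$\langle q-X_{z^*},\Gamma\rangle\ge5|\Gamma|^2+\tfrac\alpha2|q-X_{z^*}|^2.$$
Consequently,
$$\mathbb E\langle\Delta,\Gamma\rangle\ge2\|\Gamma\|^2+\tfrac\alpha4|\Delta|^2-2\|\omega\|^2.$$

A sample of $\mu_z$ is $z+s(X_z-z)+\sqrt{s(1-s)}\,G$. So Talagrand's inequality, (H1) and (3) provide couplings with
$$\|\theta_\pm\|\le2\sqrt{sK}+s(\|\Gamma\|+\|\omega\|)+\iota.$$
In (7), the terms in $\|\Gamma\|^2$ then have total coefficient at most $4s^2-4s(1-\gamma)\le0$. Also $|\Delta||\beta|\le\gamma^2|\Delta|^2/8+2|\beta|^2/\gamma^2$. Averaging over $(z,z^*)$ yields
$$u_j\le-\tfrac{\gamma^2}4w_j+Cs\Lambda e_j+2\gamma^{-2}\mathbb E\chi+\iota.$$

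*Summation.* Since $w_1\le w_0$, we have $\sum_{j=1}^mu_j\ge w_{m+1}-w_m-\gamma w_0$. Sum this over $m\le n$, and use (6) and $w_0\le2K_1/\alpha$. Up to the error terms in the statement,
$$\frac{\gamma^2}4\sum_{j\le n\text{ odd}}(n+1-j)w_j\le(1+n\gamma)w_0+\frac{Cs\Lambda nK_1}{\gamma}\le\frac{C\Lambda n\gamma K_1}{\alpha}.$$
Hence $\alpha\,\mathbb Ew_J\le C\Lambda K_1/(n\gamma)\le hK_1/2$, up to the same errors. Apply (1). ∎

A final draw from $R_{1+h/\alpha}(Z)$ returns us to level zero. That draw is itself a sampling problem, with condition number smaller by a factor of about $h$. We will solve it recursively.

## 4. Cloning an exact sample

**Theorem 5.** *For every fixed $\nu>0$, an algorithm with $O(\sqrt\kappa D^\nu)$ queries maps $X\sim\pi$ to $X'$ such that the law of $(X,X')$ is negligibly close in TV to $\pi\otimes\pi$.*

Throughout this section $\delta=D^{-\nu/4}$, and $L\le\delta^{-1/7}$ is a much smaller positive power of $D$, chosen later. All levels are at least $D^{-O(1)}$.

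### 4.1 Transport and centering

Let $s\le\sqrt\delta$, $s/L\le s'\le s/2$ and $\bar s=s-s'$. For $r\in[0,1]$, put $s(r)=s-r^2\bar s$ and solve
$$\dot W_r=-\bar s\,\Gamma_r,\qquad \Gamma_r=g_{s(r)}(y+rW_r).\tag{8}$$
In *scaled units* we divide both positions and the vectors $g_t$ by $\sqrt{s'}$. By (2), the maps $g_t$ with $t\ge s'$ are then tame. So are $\Gamma_r$ and $(W_r-W_0)/s$, as functions of $(y,W_0)$.

**Lemma 6.** *If $W_0\sim N(0,\bar sI)$, then $y+rW_r\sim R_{s\to s(r)}(y)$. Suppose also that $y\sim\pi_s$ is independent of $W_0$. Then on each interval of length at most $L^{-2}$, the process $\Gamma_r$ is negligibly close in $L^2$, uniformly in $r$, to a polynomial of bounded degree.*

*Proof.* Let $x\sim R_{s\to s'}(y)$ and $\tilde W_r=r(x-y)+\sqrt{(1-r^2)\bar s}\,G$. Completing the square shows that $x$ given $\tilde W_r=w$ has law $R_{s(r)\to s'}(y+rw)$. It follows that the conditional mean velocity of $\tilde W_r$ is $-\bar s\,g_{s(r)}(y+rw)$, and that the potential of its law has gradient $w/\bar s+r\,g_{s(r)}(y+rw)$. Thus $W_r$ and $\tilde W_r$ have the same law. Since $y+r\tilde W_r$ has the law of the Brownian bridge at level $s(r)$, the first claim follows.

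Put $H_r=\nabla g_{s(r)}(y+rW_r)$. The heat equation gives $\partial_tg_t=\frac12\Delta g_t-(\nabla g_t)g_t$. Hence $\dot\Gamma_r=\bar s\,\nabla^*H_r$, where the divergence is taken under the law of $W_r$ given $y$. Pulling this back to $W_0$, we obtain in scaled units
$$\dot\Gamma_r=\frac{\bar s}{s'}\,\nabla^*_{W_0}\big[(\nabla_{W_0}W_r)^{-1}H_r\big],\qquad H_r=\nabla_y\Gamma_r\,(I+r\nabla_yW_r)^{-1}.$$
Since $\bar s/s'\le L$, Lemma 3(a) and (5) give
$$\operatorname{dist}^{H^j}_{n'}(\Gamma)\le CL^{-1}\operatorname{dist}^{H^{j+2}}_n(\Gamma)+\iota.$$
The distances for $n=0$ are $D^{O(1)}$, with an exponent independent of $j$. A bounded number of iterations therefore makes them negligible. The last time integration gives uniformity in $r$. ∎

A *node system* at level $s$ with parameter $\theta$ is a family of at most $L^3$ random vectors $v$. Each has a level $s_v\in[s/L,s]$ and law $\pi_{s_v}$, and
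$$v=\ell_v+\sum_uc_{vu}\,g_{s_u}(u)+O_{L^2}(\iota),\qquad\sum_u|c_{vu}|\le CL\theta.\tag{9}$$
The $c_{vu}$ are known scalars, and $\ell_v$ is a known linear combination of the inputs.

**Lemma 7.** *Let $s\le\sqrt\delta$, $s'=s/L$, $T\ge0$ and $\theta=s+T\sqrt s\le2\sqrt\delta$. Let $y\sim\pi_s$, $x\sim R_{s\to s'}(y)$, and let $b$ be an independent standard Gaussian. There is a node system, determined by $(y,x,b)$, with the following properties.*

- *Each $\ell_v$ has the form $(1-r)y+rx+tb$ with $r\in[0,1]$.*
- *It contains nodes $x_1,\dots,x_k$ of level $s'$, with $k=O(1)$ and $\ell_{x_i}=x$. Given $y$, each has law $R_{s\to s'}(y)$.*
- *For some probability weights $w_i$ and some standard Gaussian $b^\circ$ independent of $y$,*
$$b-T\sum_iw_i\,g_{s'}(x_i)=b^\circ-Tg_s(y)+O_{L^2}(T\iota).\tag{10}$$

*Proof.* Write $\mathcal T(y,W_0)=y+W_1$. Put $A(x)=I-\nabla_y\mathcal T(y,W_0)$, evaluated where $\mathcal T(y,W_0)=x$. In scaled units $A/s$ is tame.

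The $y$-gradient of the log-density of $R_{s\to s'}(y)$ is $(x-y)/\bar s+g_s(y)$. For a fixed vector $e$, the continuity equation therefore gives
$$\nabla_x^*(\nabla_y\mathcal T\,e)=e\cdot\big((x-y)/\bar s+g_s(y)\big).$$
Subtracting this from $\nabla_x^*e$ gives $\nabla_x^*(Ae)=e\cdot(g_{s'}(x)-g_s(y))$. Hence, for fixed $y$, the flow
$$\dot x_t=A(x_t)b_t,\qquad\dot b_t=g_s(y)-g_{s'}(x_t)\tag{11}$$
has the form in Lemma 3(b), for the measure $R_{s\to s'}(y)\otimes N(0,I)$. In scaled position units,
$$J=\frac1{\sqrt{s'}}\begin{pmatrix}0&A\\-A^T&0\end{pmatrix},\qquad\lambda=\frac{s}{\sqrt{s'}}.$$
Since $T\lambda\le2\sqrt{\delta L}$, Taylor's theorem shows that both right sides of (11) are negligibly close to polynomials on $[0,T]$. Let $Tw_i$ and $t_i$ be the weights and nodes of Gauss quadrature, and put $x_i=x_{t_i}$. Then (10) holds with $b^\circ=b_T$. Interpolation also expresses $x_{t_i}-x$ and $b_{t_i}-b$ through the right sides of (11) at these nodes, with absolute coefficient sums $O(T)$.

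It remains to express $A(x_{t_i})b_{t_i}$ through gradients. Define $W_0$ by $\mathcal T(y,W_0)=x_{t_i}$. Then $y$, $W_0$ and $b_{t_i}$ are independent. Run $\ddot y_u=-g_s(y_u)$ from position $y$ and velocity $b_{t_i}$. This flow is stationary, and
$$A(x_{t_i})b_{t_i}=\frac d{du}\Big|_{u=0}\ \bar s\int_0^1\Gamma_r(y_u,W_0)\,dr.$$
Lemma 3(b) applies to it with $\lambda=1/\sqrt{s'}$. So on $[0,\sqrt s/L]$, both this integral and $g_s(y_u)$ are negligibly close to polynomials in $u$, as are their first derivatives. Replace the derivative by a finite difference on a bounded set of times $u$ that includes $0$. Replace every integral along (8) by composite Gauss interpolation, using Lemma 6.

The nodes are the $x_i$, the $y_u$, and the transport points $y_u+rW_r$. There are $O(L^2)$ of them, and each has the required law. Substituting the relations
$$y_u=y+ub_{t_i}-\int_0^u(u-u')g_s(y_{u'})\,du',\qquad W_0=x_{t_i}-y+\bar s\int_0^1\Gamma_r(y,W_0)\,dr$$
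gives (9). The coefficient sums are $O(s+T\sqrt s/L+TL\sqrt s)=O(L\theta)$. ∎

### 4.2 Kicks

A *kick* of level $s$, strength $\epsilon\ge0$ and order $m$ is a randomized procedure. Its inputs are a *seed* $\xi$ and a vector $\hat y$. It returns $F=\sum_iw_i\nabla V(q_i)$, where the $w_i$ are fixed probability weights. We require two properties.

- **(K1)** With the seed and the internal randomness fixed, each $q_i$ is $C$-Lipschitz in $\hat y$.
- **(K2)** Suppose $y\sim\pi_s$, $\hat y$ is a $\sqrt sL^{-4m}$-copy of $y$, and $\xi$ is an independent standard Gaussian. Then there are $\xi^\circ$ and $q_i^\circ$, with conditional laws $N(0,I)$ and $R_s(y)$ given $y$, such that
$$\|(\xi-\epsilon F)-(\xi^\circ-\epsilon g_s(y))\|\le\epsilon\,\mathcal E_m,\qquad\|q_i-q_i^\circ\|\le\mathcal E_m,\qquad\mathcal E_m=C\sqrt d\,\delta^{m/3}.$$

If $y$ is determined by other data, and the seed and the copy noise are independent of those data, then (K2) holds with these conditional laws given all the data.

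**Lemma 8.** *If $s+\epsilon\sqrt s\le\sqrt\delta\,L^{-7m^2}$, there is a kick that uses $O(L^{7m+1})$ queries.*

*Proof.* If $m=0$ or $s\le\delta^m$, take the single point $q=\hat y$. Both errors are then at most $2\sqrt{sd}$.

Otherwise we use kicks of order $m-1$, and kicks of order $m$ at level $s/L$. This recursion has bounded depth. Put $T=\sqrt2\,\epsilon$ and take the weights $w_i$ of Lemma 7. Using fresh randomness, decompose the seed into independent standard Gaussians:
$$\xi=\Big(b+\sum_i\sqrt{w_i}\,\xi_i\Big)\Big/\sqrt2.$$
Put $\sigma=\sqrt sL^{-4m+2}$, and split $\hat y$ into $\lfloor L^4/2\rfloor$ copies of $y$ with noise at most $\sigma/\sqrt2$. Use $O(\log D)$ of them, with Lemma 2 and (F1), to draw $x\sim R_{s\to s/L}(y)$ up to negligible $L^2$ error. Now consider the node system of Lemma 7.

*Sweeps.* Suppose we hold vectors within $\varrho$, in $L^2$, of independent $\sigma$-copies of all nodes. Split each into at most $L^3$ copies. Their noise is small enough for kicks of order $m-1$.

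Fix a node $v$ and put $c=\sum_u|c_{vu}|$. For any $\sigma'>0$ and fresh seeds $G_u$, the vector
$$-\sigma'\sum_u\operatorname{sign}(c_{vu})\sqrt{|c_{vu}|/c}\ \Big(G_u-\frac{\sqrt{c|c_{vu}|}}{\sigma'}\,g_{s_u}(u)\Big)$$
is a $\sigma'$-copy of $\sum_uc_{vu}g_{s_u}(u)$. Evaluate each bracket by a kick of order $m-1$. Add $\ell_v$, computed with an unused copy of $y$, and choose $\sigma'\ge\sigma/\sqrt2$ so that the total noise is $\sigma$.

By (9), (K1) and (K2), the new vectors are within $CL\theta(\mathcal E_{m-1}+\varrho)+\iota$ of independent $\sigma$-copies. Start with every vector equal to $x$. Since $CL\theta\le\delta^{1/3}$, after $O(\log D)$ sweeps the error is $O(\delta^{1/3}\mathcal E_{m-1})$.

*Output.* Since $\ell_{x_i}=x$ does not involve $y$, one more sweep can produce $\sqrt{s/L}\,L^{-4m}$-copies of the $x_i$, with error of the same order. Apply to each a kick of order $m$ and level $s/L$, with seed $\xi_i$ and strength $T\sqrt{w_i}$. Call its output $F_i$, and return $F=\sum_iw_iF_i$.

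By (10), property (K2) holds with $\xi^\circ=(b^\circ+\sum_i\sqrt{w_i}\,\xi_i^\circ)/\sqrt2$. The points $q^\circ$ of the $i$th kick have conditional law $R_{s/L}(x_i)$, and hence law $R_s(y)$ given $y$. Property (K1) follows from Lemma 2, the contraction of the sweeps, and induction.

*Admissibility and cost.* In the sweeps, the quantity $s+\epsilon\sqrt s$ grows by a factor of at most $L^{4m+2}\le L^{7m^2-7(m-1)^2}$. In the output step it decreases. We call at most $L^7$ kicks of order $m-1$, and $O(1)$ kicks of order $m$ at the next level. The calls to (F1) cost $O(L)$ in total. The query bound follows by induction. ∎

### 4.3 Proof of Theorem 5

We use Section 3 with $U(u)=V(\sqrt{3\delta}\,u)$, $s=1/3$, $\alpha=3\delta/\kappa$ and $h=\delta$. In the original units, $x$ has level $2\delta$ and $z$ has level $3\delta$.

Let $(x,z)$ be at equilibrium. Draw $y\sim R_{2\delta\to\delta}(x)$ and define $\xi$ by
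$$x=\frac{y+z}2-\sqrt{\delta/2}\;\xi.$$
By the Brownian bridge formula, $\xi$ is a standard Gaussian independent of $(y,z)$.

Consider (8) from level $3\delta$ to level $\delta$, with centre $z$. Run it backwards from $W_1=y-z$, negate $W_0$, and run it forwards to a point $y'$. Then $y'\sim R_{3\delta\to\delta}(z)$. By Lemma 6, there is a node system with parameter $O(\delta)$, whose $\ell_v$ are known vectors, such that
$$y'=2z-y-4\delta\sum_vw_v\,g_{s_v}(v)+O_{L^2}(\iota).$$
The $w_v$ are probability weights, and $v$ given $z$ has law $R_{3\delta\to s_v}(z)$.

Choose $m$ so that $\mathcal E_m$ is negligible. Then choose $L$ so small that $L^{20(m+1)^2}\le\delta^{-1/3}$. Obtain copies of the nodes by sweeps with kicks of order $m$. Write $\xi=\sum_v\sqrt{w_v}\,\xi_v$, and apply kicks of order $m$ with seeds $\xi_v$ and strengths $\sqrt{8\delta w_v}$. Set
$$x'=2z-x-2\delta\sum_vw_vF_v.$$
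By (K2), $x'$ is negligibly close in $L^2$ to $x^\circ=(y'+z)/2+\sqrt{\delta/2}\,\xi^\circ$, where $\xi^\circ$ is a standard Gaussian independent of $(y,z)$. Thus $x^\circ$ given $z$ has exactly the law $\mu_z$. Finally, $\sqrt{s\alpha}$-stir $x'$ with respect to $\mu_z$, in the units of $U$. The total cost is $O(1/\delta)$.

Define the *ideal* kernel as the conditional law of the stirred $x^\circ$ given $(z,x)$. It preserves $\mu_z$, so (H1) holds. Let $q$ be one of the points $q_i^\circ$, chosen according to its total weight. The kernel $x\mapsto q$ maps $\mu_z$ to $R_{3\delta}(z)$. Data processing, Talagrand's inequality and (4) therefore give (H2), with $\Lambda=O(1)$ and an error $\chi$ whose equilibrium mean is negligible. By (1), the actual and ideal transitions are negligibly close in TV, on average over an equilibrium input.

A round starts from a point at level zero. It adds noise to reach level $2\delta$, runs Proposition 4, and draws from $R_{3\delta+\delta\kappa}(Z)$. Apply the proposition conditionally on the input $X$, and then average over $X$. The initial average entropy is $D^{O(1)}$. The ideal chain is unconditionally stationary, so the $\chi$ terms are negligible. After $O(\log D)$ rounds, $\mathbb E\,\mathrm{KL}(\operatorname{law}(X'|X)\,|\,\pi)$ is negligible.

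To implement the last draw of a round, first sample $X_1\sim R_{3\delta}(Z_J)$ by (F1). By stationarity, $X_1$ given $Z$ has law $R_{3\delta+\delta\kappa}(Z)$. We may therefore clone it recursively. The cost satisfies
$$\mathsf C(\kappa)\le\tilde O\big(\mathsf C(2\delta\kappa)+\delta^{-5/2}\sqrt\kappa\big)\qquad(\kappa\ge\delta^{-2}).$$
For $\kappa<\delta^{-2}$, use (F1) at cost $O(\delta^{-3})$. The recursion has bounded depth, so $\mathsf C(\kappa)=\tilde O(\delta^{-3}\sqrt\kappa)$. ∎

## 5. Gradients with small Gaussian error

Fix a level $1\le\eta\le\kappa$. A *cold call* is a draw from $R_t(c)$ with known centre $c$ and $t\le1.1\eta$. A *cloning* is an application of Theorem 5 to such a law. In this section we measure lengths in units of $\sqrt\eta$.

Averaging many clones estimates a gradient accurately, but the error is not Gaussian. The next result makes it Gaussian with only a few more cold calls.

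**Proposition 9.** *Fix $\nu>0$ and $D^{-O(1)}\le\sigma\le1$. From one $\sigma D^{-\nu}$-copy of an unknown $y$, we can produce a $\sigma$-copy of $g_1(y)$, up to negligible TV error. This takes $\tilde O(1)$ cold calls and at most $\sigma^{-2}D^{2\nu}$ clonings.*

*Proof.* Let $X_i\sim R_1(y)$ be independent, with mean $\bar x=y-g_1(y)$ and cumulant tensors $\mathsf k_j$. It suffices to produce a $\sigma/2$-copy of $\bar x$.

*Matching power sums.* Put $\delta=D^{-\nu/2}$ and fix a large integer $k$. Let $n=\lceil C(\delta\sigma)^{-2}\rceil$ and $c_0=\epsilon_k\delta/\sqrt n$, where $\epsilon_k$ is a small constant. For $t\in[0,1]$, put $c_i(t)=tc_0$ for $k<i\le k+n$.

The first $k$ power sums are local coordinates near $(1,\dots,k)$. By the inverse function theorem, there are $c_1(t),\dots,c_k(t)$ such that

- $c_i(0)=i\delta$ and $|c_i|+|\dot c_i|\le C\delta$;
- $\sum_{i\le k}c_i(t)$ is constant;
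- $\sum_{i\le k+n}c_i(t)^j$ is constant for $2\le j\le k$.

Put $S_t=\sum_ic_i(t)(X_i-\bar x)$. We claim that
$$\mathrm{TV}(S_0+G,\ S_1+G)\le C\sqrt d\,\delta^{k+1}.\tag{12}$$

Let $|\psi|\le1$ and $\Psi(w)=\mathbb E\psi(w+G)$. Bessel's inequality for Hermite polynomials gives $|\nabla^j\Psi|\le\sqrt{j!}$. Let
$$A_j(x)=\nabla_\theta^j\,\frac{e^{\theta\cdot x}}{\mathbb Ee^{\theta\cdot X_1}}\bigg|_{\theta=0}$$
be the Appell polynomials. For a smooth $f$, put $P=\sum_{j<k}\langle\mathbb E\nabla^jf(X_1),A_j\rangle/j!$. All derivatives of $f-P$ of order less than $k$ have mean zero. Applying the Poincaré inequality $k$ times gives $\|f-P\|\le\|\nabla^kf\|$. Moreover, $\mathbb E[(X_1-\bar x)\otimes A_j(X_1)]=\mathsf k_{j+1}$ for $j\ge1$.

Apply this to $\nabla\Psi(S_t)$ as a function of $X_i$:
$$\mathbb E\langle X_i-\bar x,\nabla\Psi(S_t)\rangle=\sum_{j=1}^{k-1}\frac{c_i^j}{j!}\big\langle\mathsf k_{j+1},\mathbb E\nabla^{j+1}\Psi(S_t)\big\rangle+O(\sqrt d\,|c_i|^k).$$
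Multiply by $\dot c_i$ and sum over $i$ to get $\frac d{dt}\mathbb E\Psi(S_t)$. The main terms cancel because the power sums are constant. This proves (12).

*Removing the non-Gaussian part.* Put $M=nc_0\bar x$ and $Y=G+\sum_ic_i(1)X_i$. By (12), $Y-M$ has, up to negligible error, the law of $G+\sum_{i\le k}c_i(0)X_i$. Draw $(X_1',\dots,X_k')$ from the posterior of this latter model given the observation $Y-M$. Then
$$Y-\sum_{i\le k}c_i(0)X_i'\tag{13}$$
is a $1$-copy of $M$.

The posterior has the form in Lemma 2, with $f=\sum_iV(x_i)$, $Q=I+cc^T$ and $\ell_i=y+c_i(Y-M)$, where $c=(c_i(0))_{i\le k}$. Since $|c|=O(\delta)$, running that chain requires only $O(\log D)$ constant-noise copies of $y$ and one $1$-copy of $M$, which we split. The output (13) is $|c|^2$-Lipschitz in this input copy.

Now iterate the construction with fresh $Y$, starting from the guess $0$ for $M$. After $O(\log D)$ iterations, the result is negligibly close in $L^2$ to the run started from a true copy. Adding a final standard Gaussian and using (1) gives a $\sqrt2$-copy of $M$ in TV. Divide by $nc_0$.

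*Generating the $X_i$.* Run the chain of Lemma 2 for $R_1(y)$, using cold calls for the first $O(\log D)$ steps. After that the chain is stationary up to negligible error. Its current state is then an exact sample of the next law to be drawn from, so each later draw can be a cloning. Keep one state every $O(\log D)$ steps. In total we use $\tilde O(n)$ clonings and $\tilde O(n)$ constant-noise copies of $y$. Splitting the input provides these copies. ∎

## 6. A half-turn that is stable far from equilibrium

Let $U$ be as in Section 3, and assume in addition that $\nabla U$ is tame. Let $h$ be a fixed negative power of $D$, and put $s=\sin^2h$. For fixed $z$ and $|t|\le h$, define
$$\Pi_t(dp,d\zeta)\propto\exp\Big(-U(z+p\sin t+\zeta\cos t)-\tfrac12|p|^2-\tfrac12|\zeta|^2\Big).$$
The normalizing constant does not depend on $t$. Under $\Pi_t$, the argument of $U$ has law $R_1(z)$. Under $\Pi_{\pm h}$, the point $z\pm p\sin h$ has law $\mu_z$. The flow
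$$\dot p=-\cos t\,\nabla U,\qquad\dot\zeta=\sin t\,\nabla U\tag{14}$$
preserves volume and the exponent, so it transports the family $\Pi_t$.

A numerical version of (14) creates entropy. We will show that redrawing $\zeta$ at a random time removes at least as much.

### 6.1 One flight

A *flight* starts at a time $t_0\in[-h,h)$. The variable $p$ has an arbitrary law, and $\zeta$ has its $\Pi_{t_0}$-conditional law given $p$. Put $\mathcal I=[t_0,h]$, and take $k+1$ equally spaced nodes in $\mathcal I$. Solve the contractive system
$$y_t=z+p\sin t+\zeta\cos t-\int_{t_0}^t\sin(t-u)\,\tilde f_u\,du,\qquad f_t=\nabla U(y_t),\tag{15}$$
where $\tilde f$ is the polynomial that interpolates $f$ at the nodes.

Let $\mathsf m$ be the equal mixture of the uniform law on $\mathcal I$, the uniform law on the nodes, and the point mass at $h$. Draw $\tau\sim\mathsf m$, then draw $u$ uniformly in $[t_0,\tau]$, and put
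$$\hat p=p-\int_{t_0}^\tau\cos t\,\tilde f_t\,dt-(\tau-t_0)\cos u\,(f_u-\tilde f_u).\tag{16}$$

**Lemma 10.** *Let $K$ be the relative entropy of $(p,\zeta)$ with respect to $\Pi_{t_0}$, and let $\Pi_\tau^p$ be the $p$-marginal of $\Pi_\tau$. For a sufficiently large constant $k$, uniformly in $z$,*
$$\mathbb E_\tau\,\mathrm{KL}\big(\operatorname{law}(\hat p\,|\,\tau)\,\big|\,\Pi_\tau^p\big)\le(1+\iota)K+\iota,\qquad\sup_t\,\mathrm{KL}\big(\operatorname{law}(y_t)\,\big|\,R_1(z)\big)\le3K+\iota.$$

*Proof.* Constant forces are integrated exactly. After subtracting the mode of $\Pi_t$ and a linear part of $U$, we may therefore assume that $z=0$ and $\nabla U(0)=0$. Then $\|p\|^2+\|\zeta\|^2\le C(d+K)$. Write $\iota'=\iota\sqrt{1+K}$ and $\|F\|_1^2=\|F\|^2+\|\nabla F\|^2$. All norms are taken under the actual law of the flight.

*Step 1: entropy balance.* Define
$$p_t=p-\int_{t_0}^t\cos u\,f_u\,du,\qquad\zeta_t=\frac{y_t-p_t\sin t}{\cos t}.$$
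The map $\Theta_t:(p,\zeta)\mapsto(p_t,\zeta_t)$ is tame, with Jacobian $I+O(h)$. Derivative norms in the initial variables and in the time-$t$ variables are therefore comparable. Let $\rho_t$ be the law of $(p_t,\zeta_t)$. This pair solves (14) with the additional $\zeta$-velocity
$$r_t=\frac1{\cos^2t}\int_{t_0}^t\cos u\,(f_u-\tilde f_u)\,du.$$
Hence $\frac d{dt}\mathrm{KL}(\rho_t|\Pi_t)=\mathbb E\nabla_\zeta^*r_t$, with $r_t$ regarded as a function of $(p_t,\zeta_t)$.

For a $\frac12$-Lipschitz vector field $v$, the change of variables formula gives
$$\mathrm{KL}\big((\mathrm{id}+v)_\#\rho_t\,|\,\Pi_t\big)\le\mathrm{KL}(\rho_t|\Pi_t)+\mathbb E\nabla^*v+\|v\|_1^2.\tag{17}$$
Here we used $|\log\det(I+B)-\operatorname{tr}B|\le|B|^2$ when $B$ has operator norm at most $\frac12$. Define
$$\mathcal D_t=\sup\big\{\mathbb E\nabla_\zeta^*\psi-\|\psi\|_1^2:\ \psi\text{ is a smooth }\tfrac14\text{-Lipschitz function of }(p_t,\zeta_t)\big\},\qquad\mathcal D=\int\mathcal D_t\,d\mathsf m.$$
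By (17), $0\le\mathcal D_t\le\mathrm{KL}(\rho_t|\Pi_t)<\infty$.

Put $a_n=\operatorname{dist}_n(f)$ and $c_n=a_n+\operatorname{dist}_n(\nabla f)$, with derivatives taken in the initial variables. Since $\mathsf m$ charges every node, interpolation is bounded on $L^2(\mathsf m)$. Thus $\int\|f_t-\tilde f_t\|_1^2\,d\mathsf m\le Cc_k^2$. Taking $\psi=\pm r_t$ gives
$$\int_{\mathcal I}|\mathbb E\nabla_\zeta^*r_t|\,dt\le Ch\mathcal D+Ch^2c_k^2.\tag{18}$$

The error $e=\hat p-p_\tau$ is $O(h)$-Lipschitz, and its average over $u$ vanishes pointwise. Apply (17) with $v=(e,-\psi)$, average over $u$, discard $\zeta$, and optimize over $\psi$. Together with (18), this yields
$$\mathbb E_\tau\,\mathrm{KL}\big(\operatorname{law}(\hat p|\tau)\,|\,\Pi_\tau^p\big)\le K-\mathcal D+Ch\mathcal D+Ch^2c_k^2.\tag{19}$$

*Step 2: $\mathcal D$ controls the interpolation error.* Let $n\le k$. In $\zeta_t$, $\nabla y_t$ and $\nabla\Theta_t$, the forces enter only through time integrals. Use (5), and replace the trigonometric factors by Taylor polynomials. For some $n'\ge n$,
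$$\operatorname{dist}_{n'}\Big(\frac{\zeta_t}{\cos t}\Big)+\operatorname{dist}_{n'}(\nabla y_t)+\operatorname{dist}_{n'}\Big(\frac{(\nabla\Theta_t)^{-1}}{\cos t}\Big)\le Chc_n+\iota'.\tag{20}$$

Let $F$ be $f$ minus its projection onto polynomials of degree $n'$. The field $\psi_t=hF_t/\cos t$ is admissible in the definition of $\mathcal D_t$. By the definition of $\nabla^*_\zeta$,
$$\langle F_t,f_t\rangle=\frac1h\nabla_\zeta^*\psi_t-\Big\langle F_t,\frac{\zeta_t}{\cos t}\Big\rangle+\operatorname{tr}\Big(\nabla F_t\,\frac{(\nabla\Theta_t)^{-1}}{\cos t}\binom0I\Big).$$
Integrate against $\mathbb P\otimes\mathsf m$. The left side becomes $a_{n'}^2$. Both $F$ and $\nabla F$ are orthogonal to polynomials of degree $n'$, so (20) bounds the last two terms. We obtain
$$a_{n'}^2\le\mathcal D/h+Chc_n^2+\iota'^2.\tag{21}$$

Given the initial $p$, the potential of the initial $\zeta$ has tame gradient. Lemma 3(c), applied to $F_t$ conditionally on $p$, gives
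$$\operatorname{dist}_{n'}(\nabla_\zeta f)\le h^{-1/4}a_{n'}+\iota.$$
Also $\nabla f_t=\nabla_\zeta f_t\,(\nabla_\zeta y_t)^{-1}\,\nabla y_t$. Combining (5), (20) and (21), we find a degree $n''$ with
$$c_{n''}\le Ch^{1/4}c_n+Ch^{-3/4}\sqrt{\mathcal D}+\iota'.$$

Start from $c_0\le C\sqrt{d+K}$ and iterate a bounded number of times. The degrees and the number of iterations depend on the exponent of $h$ and on the target accuracy, but not on $k$. We may therefore take $k$ larger than all these degrees. This gives
$$h^2c_k^2\le Ch^{1/2}\mathcal D+\iota(1+K).$$

The right side of (19) is now at most $K-\mathcal D/2+\iota(1+K)$. This proves the first claim, and shows that $\mathcal D\le2K+\iota(1+K)$. The second claim follows from (18) and data processing. ∎

### 6.2 The half-turn

Put $\sigma=\sqrt{s\alpha}$. Given $(z,x)$, set $p=(z-x)/\sin h$ and $t_0=-h$, and draw $\zeta$ from its conditional law. Then repeat the following steps.

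1. Perform a flight, obtaining $\tau$ and $\hat p$.
2. Observe a $\sigma$-copy of $\hat p$, and redraw $(p,\zeta)$ from the posterior under $\Pi_\tau$.
3. Set $t_0=\tau$.

When $t_0=h$, return $x'=z+p\sin h$. If this has not happened after $B=C\log D$ flights, return a fresh sample of $\mu_z$. That event has probability at most $(2/3)^B$, which is negligible.

**Proposition 11.** *This is a half-turn with $\Lambda=\tilde O(1)$ and uniformly negligible $\chi$.*

*Proof.* The stopping times are drawn independently of the state, and step 2 does not increase relative entropy. By Lemma 10, the expected relative entropy after each flight is at most $(1+\iota)K+\iota$. Convexity gives (H1).

Let $q=y_t$, where $t$ has density $\cos t/(2\sin h)$ on $[-h,h]$ and $y_t$ belongs to the flight that covers $t$. If no flight covers $t$, take $q\sim R_1(z)$. Lemma 10 and Talagrand's inequality give $W_2^2(\operatorname{law}(q),R_1(z))\le CBK+\iota$.

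The vector $x+x'-2z$ equals $\sin h$ times the total change in $p$. Since (16) is unbiased, the forces contribute $-2s\,\mathbb E\nabla U(q)$ to its mean. By (4), the stirrings in step 2 contribute at most $CB\sqrt s\,\sigma^2\sqrt{K+\iota}$ to $|\beta|$.

On the exceptional event, the remaining discrepancy is $\sin h$ times the deviation of the last mean of $p$ from its equilibrium value $-\sin t_0\,\nabla U_1(z)$. By the Talagrand and Cauchy–Schwarz inequalities, this contributes at most $\iota\sqrt{1+K}$. Hence (H2) holds. ∎

## 7. Proof of Theorem 1

Fix a small $\nu>0$, and put $N=D^\nu$ and $h=D^{-\nu^2}$. Let $\mathsf Q(\kappa)$ be the cost of sampling, to negligible TV error, a target with condition number at most $\kappa$. For $\kappa\le N^2$, (F1) gives $\mathsf Q(\kappa)=O(N^3)$.

For $\kappa>N^2$, put
$$\eta=\kappa/N^2,\qquad U(u)=V_\eta\big(\sqrt{\eta/10}\;u\big).$$
Then $\alpha I\preceq\nabla^2U\preceq I/10$ with $\alpha=\eta/(10(\kappa+\eta))\asymp N^{-2}$. By (2), $\nabla U$ is tame.

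**Rounds.** Start from a unit Gaussian at the minimizer. Its relative entropy with respect to $\pi$ is $D^{O(1)}$. A round adds Gaussian noise to reach the level of $Z_0$, runs Proposition 4 with the half-turn of Proposition 11, and returns to level zero by drawing from $R_t(Z)$. In the original units, $t=1.1\eta+h(\kappa+\eta)$, so this last draw costs at most $\mathsf Q(3h\kappa)$.

Each round halves the relative entropy, up to a negligible term. Hence $O(\log D)$ rounds suffice. Each round uses $\tilde O(N/h^2)$ half-turns.

**Cost of a half-turn.** Consider a draw from $\mu_z$, or from one of the conditional laws of $\Pi_t$ in Section 6.2. Under the Gaussian factors alone, the argument of $U$ is an isotropic Gaussian with variance at most $1$. So each such draw is one cold call followed by Gaussian sampling.

It remains to produce a $\sigma$-copy of $\hat p$, where $\sigma\asymp h/N$. The system (15) contracts by a factor $O(h^2)$, so a bounded number of Picard iterations solves it to negligible error. Thus $\hat p$ is negligibly close to an expression of bounded size, built from known vectors, linear combinations and $\nabla U$.

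Evaluate this expression recursively by independent copies, using Proposition 9 for each occurrence of $\nabla U$. Choose the exponent in that proposition so small that all required noise levels are at least $\sigma/N$. By (1), the result is a $\sigma$-copy of $\hat p$ up to negligible TV error.

A half-turn therefore needs $\tilde O(1)$ cold calls and $\tilde O(N^2/\sigma^2)=\tilde O(N^5)$ clonings. A cold call costs at most $\mathsf Q(3\kappa/N^2)$. By Theorem 5, a cloning costs $O(N\sqrt\kappa)$.

**The recursion.** We have shown that
$$\mathsf Q(\kappa)\le\tilde O\Big(\mathsf Q(3h\kappa)+Nh^{-2}\,\mathsf Q(3\kappa/N^2)+N^8\sqrt\kappa\Big).$$
For $\mathsf q(\kappa)=\mathsf Q(\kappa)/\sqrt\kappa$, this gives
$$\mathsf q(\kappa)\le\tilde O\Big(\mathsf q(3h\kappa)+h^{-2}\,\mathsf q(3\kappa/N^2)+N^8\Big).$$
The recursion has depth $O(\nu^{-2})$. Only finitely many accuracy orders therefore need to be chosen, and the accumulated logarithmic factors remain polylogarithmic. Along any branch, the second term is used at most $1/\nu$ times. Hence
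$$\mathsf q(\kappa)=\tilde O\big(h^{-2/\nu}N^8\big)=\tilde O(D^{10\nu}).$$

Every loop has a deterministic length bound, so the query bound holds on every run. Pinsker's inequality gives TV error at most $1/D\le\varepsilon$. Take $D$ to be the larger of $\kappa d/\varepsilon$ and the required constant, and replace $\nu$ by $\nu/11$. ∎
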